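\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\DD}{\mathbf D}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\rd}{\partial}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Soliton resolution and the log-log law for CSS]{Soliton resolution and the log-log law for the focusing Chern--Simons--Schr\"odinger equation with arbitrary mass}
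\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equivariant Chern--Simons--Schr\"odinger equation with coupling $g$ slightly above the self-dual value $1$. This $L^2$-critical equation has solutions of negative energy. With no restriction on the mass, we prove that every finite energy blow-up solution is asymptotically the sum of exactly one modulated ground state and a fixed $L^2$ profile. Its scale either obeys the exact log-log law or is $O(T-t)$. Every negative energy solution blows up with the log-log law, as predicted by Berg\'e, de Bouard and Saut in 1995. Soliton resolution follows for all data in the weighted space $H^{1,1}$. The proof uses no numerically verified spectral property.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns large solutions of the equivariant Chern--Simons--Schr\"odinger equation on the focusing side of the self-dual coupling. Theorem \ref{main} describes the profile and the rate of every finite energy blow-up, whatever the mass, and gives soliton resolution in $H^{1,1}$.

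For an equivariance index $m\in\mathbb Z$ and a coupling $g$, the equation is
\begin{equation}\label{CSS}\tag{CSS}
i(\rd_t+iA_t[u])u+\rd_r^2u+\frac1r\rd_ru-\frac{a[u]^2}{r^2}u+g|u|^2u=0,
\end{equation}
where
\[
a[u]=m-\frac12\int_0^r|u|^2r'dr',\qquad A_t[u]=-\int_r^\infty a[u]|u|^2\frac{dr'}{r'}.
\]
It is the Jackiw--Pi model \cite{JP} in the Coulomb gauge, for fields $u(t,r)e^{im\theta}$. We write $\int=2\pi\int r\,dr$. The mass $M[u]=\int|u|^2$ is conserved, and so is the energy
\begin{equation}\label{energy}
E[u]=\int\frac12|\rd_ru|^2+\frac{a[u]^2}{2r^2}|u|^2-\frac g4|u|^4=\frac12\int|\DD_uu|^2-\frac{g-1}4\int|u|^4,
\end{equation}
where $\DD_u=\rd_r-a[u]/r$. The equation is invariant under phase rotations, the $L^2$-scaling, and the pseudoconformal transform $[\mathcal Cu](t,r)=|t|^{-1}e^{ir^2/4t}u(-1/t,r/|t|)$. We set
\[
f_{\la,\gamma}(r)=\la^{-1}e^{i\gamma}f(r/\la).
\]

We recall what is known for $m\ge0$. For $g<1$ all $L^2$ solutions scatter \cite{LS}. At the \emph{self-dual} coupling $g=1$ the energy is a perfect square. Its nontrivial zeros are the modulations of the vortex
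\[
Q(r)=\sqrt8(m+1)\frac{r^m}{1+r^{2m+2}}.
\]
For this coupling, Kim, Kwon and Oh \cite{KKO} proved soliton resolution in $H^{1,1}$, with at most one soliton and with $\la(t)\lesssim T-t$ at a blow-up time. Their argument bounds the distance to $Q$ by the conserved energy. Constructions and finer classifications for $g=1$ can be found in \cite{KK1,KK2,KKO2,Kim}, and a parallel resolution theorem for the Calogero--Moser derivative NLS in \cite{TKK}.

For $g>1$ the energy takes negative values and no longer controls the distance to a soliton. Standing waves exist \cite{BHS}, and solutions below the least mass of a standing wave scatter \cite{LS}. Solutions at that mass are studied in \cite{LL,Dod}. Above it, Berg\'e, de Bouard and Saut proved blow-up for negative energy and finite variance \cite{BBS1}, and derived a log-log rate formally \cite{BBS2}. This rate is recorded as an expectation in \cite{KKO}. We know of no earlier proof of it, even for a single solution.

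Let $H^1_m$ and $H^{1,1}_m$ be the $m$-equivariant parts of $H^1$ and of $\{f\in H^1:|x|f\in L^2\}$, and let $\Delta^{(m)}$ be the Laplacian on $m$-equivariant functions.

\begin{thm}[Soliton resolution and blow-up rates for arbitrary mass]\label{main}
For each $m\ge0$ there is $g_*(m)>1$ such that the following hold for $1<g<g_*(m)$.
\begin{itemize}
\item (Ground state) Among nonzero $u\in H^1_m$ with $E[u]\le0$, the least mass is attained by a positive function $Q_g$, unique up to scaling and phase. For some $\om>0$, $e^{i\om t}Q_g$ solves \eqref{CSS}.
\item (Finite-time blow-up) Let $u$ be an $H^1_m$ solution that blows up at $T<\infty$. There are continuous $\la(t),\gamma(t)$ and $z^*\in L^2$ such that
\begin{equation}\label{res}
u(t)-[Q_g]_{\la(t),\gamma(t)}\to z^*\quad\text{in }L^2\text{ as }t\to T.
\end{equation}
Moreover, either
\begin{equation}\label{loglog}
\la(t)^2=(2\pi\om+o(1))\frac{T-t}{\log|\log(T-t)|},
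\end{equation}
or $\la(t)\lesssim_u T-t$.
\item (Negative energy) Every $H^1_m$ solution with $E[u]<0$ blows up in finite time and satisfies \eqref{loglog}.
\item (Global solutions) Let $u$ be a forward global $H^{1,1}_m$ solution. Either $u$ scatters, or there is $u^*\in L^2$ such that
\[
u(t)-[Q_g]_{\la(t),\gamma(t)}-e^{it\Delta^{(m)}}u^*\to0\quad\text{in }L^2\text{ as }t\to\infty.
\]
In the latter case either $\la(t)^2=(2\pi\om+o(1))\,t/\log\log t$, or $\la(t)\lesssim_u1$.
\end{itemize}
When $m<0$ and $1<g<\frac32$, every $H^{1,1}_m$ solution is global and scatters.
\end{thm}

\begin{rem}[Both regimes occur]
Since $E[Q]<0$, the law \eqref{loglog} holds on a nonempty open subset of $H^1_m$. It never occurs for $g=1$, by \cite{KKO}. The pseudoconformal transform of $e^{i\om t}Q_g$ has $\la(t)=T-t$.
\end{rem}

\begin{rem}[Comparison with NLS]
For the mass-critical NLS, the analogues of \eqref{res} and of the dichotomy are theorems of Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,R}; see also \cite{Per}. They require the mass to be close to that of the ground state, and they rely on a spectral property that was checked numerically in two dimensions \cite{FMR}. For arbitrary mass, Kwak and Kwon \cite{KwK} exclude self-similar blow-up and prove an averaged log-log bound for radial solutions. Zhang \cite{Zh} proves that the mass concentrates at finitely many points. Neither work identifies the profile or the amount of concentrated mass. Theorem \ref{main} does both for \eqref{CSS}, with $g_*$ independent of the mass.
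\end{rem}

\begin{rem}[Limitations]
The number $g_*(m)$ comes from compactness arguments and is not explicit. We do not treat large $g$, non-equivariant solutions, or general global solutions of infinite variance. In the second regime we give no lower bound for $\la$.
\end{rem}

\noindent\textbf{Strategy of the proof.} By the pseudoconformal transform it suffices to study finite-time blow-up.

\emph{1. The exterior is defocusing.} It was observed in \cite{KK1,KKO} that outside the soliton the equation has negative equivariance index. We sharpen this with a pointwise inequality (Lemma \ref{calib}) that has room to spare for $g>1$ and is uniform in the mass. It gives a Morawetz estimate in the style of \cite{OT}. From this we obtain $z^*$, and we show that the concentrated mass $M_*$ is close to $M[Q]$.

\emph{2. Radiation.} A virial identity with a self-similar, exponentially growing weight limits the time that $\la^2/(T-t)$ can stay above a given level. The constant is sharp. This is a Carleman estimate in the spirit of \cite{FH,EKPV}; Carleman estimates were first used for log-log bounds in \cite{KwK}.

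\emph{3. Quantization.} To prove $M_*=M[Q_g]$ we average the equation over long time intervals, in place of a Liouville theorem as in \cite{MM,MR2}. We use the local virial identity of \cite{MR1}. Its quadratic remainder is removed by a finite rank correction, built from the conjugation identity of \cite{KK2} and Wiener's theorem. This replaces the spectral property. What remains says, roughly, that $M_*>M[Q_g]$ forces the soliton to rotate with mean frequency at most $-\om$. A virial identity with the weight $r^{2m+2}$ shows that the mean frequency is almost nonnegative.

\emph{4. Rates.} The dichotomy and the lower bound for $\la$ in \eqref{loglog} follow the scheme of \cite{MR1,R}. The matching upper bound comes from Step 2.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{pre} contains notation, known facts and virial identities. Section \ref{neg} treats $m<0$, and Section \ref{pos} treats $m\ge0$.

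\section{Preliminaries}\label{pre}

\subsection{Notation}
We set
\[
\ka=g-1,\qquad\nu=m+2,\qquad k=2m+2.
\]
We write $\|\cdot\|$ for the $L^2$ norm, $(f,h)=\int\Re(\bar fh)$, $\La=r\rd_r+1$, $\xi=\log r$, and $\Delta=\rd_r^2+r^{-1}\rd_r$. Further, $|f|_j=\max_{i\le j}|(r\rd_r)^if|$ and $|f|_{-1}=|f|_1/r$. The smooth cutoff $\chi_R=\chi(\cdot/R)$ equals $1$ for $r\le R$ and $0$ for $r\ge2R$. Given $\la,\gamma$, we write $f^\sharp=f_{\la,\gamma}$ and denote the inverse operation by $\flat$. The rescaled variables are $y=r/\la$ and $ds=dt/\la^2$.

For the function $u$ under discussion we abbreviate
\[
a=a[u],\quad\rho=|u|^2,\quad J=\Im(\bar u\rd_ru),\quad\psi=\DD_uu,\quad e=|\rd_ru|^2+a^2\rho/r^2.
\]
Then $\int e=\|\psi\|^2+\frac12\int\rho^2$. The equation is $iu_t=\nabla E[u]=(-\Delta+V[u])u$ with $V[u]=a^2/r^2+A_t-g\rho$.

Unless stated otherwise, constants depend only on $m$, and $o(1)$ tends to zero as $\ka\to0$, uniformly over all solutions.

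We use the standard Cauchy theory \cite{LS,LL}. The equation is locally well-posed in $L^2_m$, and $H^1_m$ and $H^{1,1}_m$ regularity persist. A solution with finite $L^4_{t,x}$ norm on its forward lifespan is global and scatters. At a finite blow-up time of an $H^1_m$ solution, $\|u(t)\|_{\dot H^1}\to\infty$. Also $\int e\sim_{M[u]}\|u\|_{\dot H^1}^2$ for $m\ge0$ \cite[Lemma 3.1]{LL}.

\subsection{Linearization at the vortex}
Let $m\ge0$. We have $a[Q]=-\nu+k/(1+r^k)$ and $M[Q]=4\pi k$. Let $\HH$ be the space with norm $\|\rd_rf\|+\|f/r\|$. For $m=0$ the second term is replaced by $\|\langle\log_-r\rangle^{-1}f/r\|$. The differential of $w\mapsto\DD_ww$ is denoted $L_w$, and
\[
Lf:=L_Qf=\DD_Qf+\frac Qr\int_0^rQ\Re f\,r'dr'.
\]
Fix a real $\ZZ_1$ and a purely imaginary $\ZZ_2$ in $C_c^\infty(0,\infty)$ with $(\La Q,\ZZ_1)\ne0$ and $(iQ,\ZZ_2)\neq0$. Let
\[
\Sigma_0=\{f\in\HH:(f,\ZZ_1)=(f,\ZZ_2)=0\},\qquad\Sigma=Q+\Sigma_0 .
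\]
We quote from \cite[Section 2 and Lemma 4.2]{KKO}:
\begin{gather}
\|Lf\|\sim\|f\|_\HH\quad\text{for }f\in\Sigma_0,\label{coer}\\
L\La Q=L(iQ)=0,\qquad L^*(rQ)=kQ,\qquad L^*(irQ)=-2i\La Q,\label{ker}\\
\|\DD_vv\|\gtrsim\|v\|_{\dot H^1}\quad\text{if }M[v]\le\tfrac12M[Q].\label{sub}
\end{gather}
The last holds because, by that lemma, a function of bounded mass with $\|\DD_vv\|\ll\|v\|_{\dot H^1}$ is $\HH$-close to $Q$ after modulation.

The conjugation identity of \cite{KK2} reads
\begin{equation}\label{conj}
LiL^*=iH,\qquad H=-\Delta+\frac{(a[Q]+1)^2}{r^2}-\frac{Q^2}2=\big(\DD_Q-\tfrac1r\big)^*\big(\DD_Q-\tfrac1r\big).
\end{equation}
The operator $H\ge0$ is essentially self-adjoint on $C_c^\infty(0,\infty)$. By ODE asymptotics it has no positive eigenvalue. Its kernel is $\mathbb C\,rQ$ for $m\ge1$ and is trivial for $m=0$.

The map $w\mapsto\nabla^2E[w]$ is polynomial from $H^1_m$ to bounded bilinear forms on $\HH$, and is affine in $\ka$. For the local quartic term this follows from $|f|\lesssim\langle\log_-r\rangle^{1/2}\|f\|_\HH$. For the nonlocal terms, use the weighted $L^1$ estimates of \cite[Section 2.4]{KKO}. Put the weight $r^{-1}\langle\log_-r\rangle^{-1}$ on the two factors in $\HH$ and $\langle\log_-r\rangle^2$ on another factor.

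We say that $w$ is \emph{near $Q$} if $w\in\Sigma$ and $\|w-Q\|_{H^1}=o(1)$. For $w,w'$ near $Q$, \eqref{coer} and Taylor's formula give
\begin{equation}\label{convex}
E[w]-E[w']-(\nabla E[w'],w-w')\sim\|w-w'\|_\HH^2.
\end{equation}
Taking $w'=Q$ shows that $\|w-Q\|_\HH+\|\DD_ww\|\lesssim\sqrt\ka$ whenever $E[w]\le\ka$. By splitting the integral at $r=1/\ka$, we also have
\begin{equation}\label{Qv}
\int|Q|_1|v|\lesssim\ka^{2/5}\qquad\text{if }\|v\|_\HH\lesssim\sqrt\ka\text{ and }\|v\|\lesssim1.
\end{equation}

If $u=w^\sharp$ solves \eqref{CSS} with $w\in\Sigma$, then $w_s=\VV(w)$, where
\[
\VV(w)=-\beta\La w-i\eta w-i\nabla E[w],\qquad\beta=-\la_s/\la,\quad\eta=\gamma_s.
\]
Here $\beta=\beta(w)$ and $\eta=\eta(w)$ are determined by $(\VV(w),\ZZ_j)=0$. They vanish at $(w,\ka)=(Q,0)$. Near $Q$, their differentials lie in $\HH^*$ and depend continuously on $(w,\ka)\in H^1\times\mathbb R$. The same is true of $w\mapsto(\VV(w),\phi)$ for a fixed test function $\phi$. For a functional $G(w)$, we write $\rd_sG$ for its derivative along $\VV$.

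\subsection{Virial identities}
Let $X=r\theta(r)$ and $D=X'+\theta$. Since $\rd_r(a^2/r^2+A_t)=-2a^2/r^3$, solutions satisfy
\begin{gather}
\frac d{dt}\int\phi\rho=\int\phi_t\rho+2\phi_rJ,\qquad\frac d{dt}\int XJ=\MM_\theta[u],\label{vir}\\
\MM_\theta[u]:=\int2X'|\rd_ru|^2+2\theta\frac{a^2}{r^2}\rho-\frac12(\Delta D)\rho-\frac g2D\rho^2.\notag
\end{gather}
In particular $\MM_1=4E$. We need two other forms of $\MM_\theta$, for weights with $\theta=O(r^2)$ at the origin.

First substitute $\rd_ru=\psi+au/r$ and $\rho'=2\Re(\bar u\psi)+2a\rho/r$, and integrate by parts. This gives
\begin{equation}\label{sd}
\MM_\theta=\int2X'|\psi|^2+\big[r\theta''+(3+2a)\theta'\big]\Re(\bar u\psi)-\frac\ka2D\rho^2.
\end{equation}

Next, suppose that $\theta>0$ and $\sigma:=\rd_\xi\log\theta\ge0$. Then $X'=(1+\sigma)\theta$. Put $F=\sqrt{X'}\,|u|$ and use $|\rd_ru|^2=(\rd_r|u|)^2+J^2/\rho$. An integration by parts gives
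\begin{gather}
\MM_\theta=\int2F_r^2+2X'\frac{J^2}\rho+\frac\theta{2r^2}(4a^2+\Xi)\rho-\frac{g(2+\sigma)}{2(1+\sigma)}\rho F^2,\label{hardy}\\
\Xi:=\sigma\sigma_\xi-\sigma^2+(1+\sigma)\rd_\xi^2\log(1+\sigma).\notag
\end{gather}
Since $\int\rho F^2=4\int(a+\nu)FF_r/r$, for small $\ka$ we deduce
\begin{equation}\label{hardy2}
\MM_\theta\ge\int F_r^2+2X'\frac{J^2}\rho+\frac\theta{2r^2}\big[4a^2+\Xi-9(1+\sigma)(a+\nu)^2\big]\rho.
\end{equation}

\section{Proof of Theorem \ref{main} when $m<0$}\label{neg}

The following inequality holds for every $m$. It is the source of all our estimates that are uniform in the mass.

\begin{lem}[Pointwise inequality]\label{calib}
Let $W>0$ and $c$ be smooth functions of $\xi$. Put $F=\sqrt W|u|$, $f=r|u|$ and $j=2-\rd_\xi\log W$. On any interval where $B=-a-\mathrm{const}$ is positive,
\begin{equation}\label{cal}
F_\xi^2+(c^2B^2-c_\xi B)F^2-\Big(c-\frac j{8B}\Big)f^2F^2\ge\rd_\xi\Big(\frac{f^2F^2}{8B}-cBF^2\Big).
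\end{equation}
Consequently, if $a(R)\le-1$, then
\begin{equation}\label{ext}
\int_{r\ge R}\rho^2\le4\int_{r\ge R}|\psi|^2+\pi R^2\rho(R)^2.
\end{equation}
\end{lem}

\begin{proof}
We have $B_\xi=f^2/2$ and $(f^2)_\xi F^2=f^2(F^2)_\xi+jf^2F^2$. Hence the difference of the two sides of \eqref{cal} is $(F_\xi+cBF-f^2F/4B)^2$. Now take $W=c=1$ and $B=-a$. Then
\[
r^2|\psi|^2\ge(F_\xi+BF)^2\ge\Big(\frac12-\frac1{4B}\Big)f^2F^2+\rd_\xi\frac{f^2F^2}{8B},
\]
and \eqref{ext} follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $m<0$]
Here $a\le-1$ everywhere. Letting $R\to0$ in \eqref{ext} gives $\int\rho^2\le4\|\psi\|^2$. Therefore
\begin{equation}\label{negcoer}
E[u]\ge(\tfrac12-\ka)\|\psi\|^2\ge\tfrac13(\tfrac12-\ka)\int e\ge\tfrac13(\tfrac12-\ka)\|u\|_{\dot H^1}^2.
\end{equation}
So $H^1_m$ solutions are global when $\ka<\frac12$. If an $H^{1,1}_m$ solution did not scatter, its pseudoconformal transform would be an $H^1_m$ solution blowing up in finite time.
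\end{proof}

\section{Proof of Theorem \ref{main} when $m\ge0$}\label{pos}

From now on $m\ge0$ and $\ka>0$ is small.

\begin{proof}[Proof of the statement on global solutions, assuming the blow-up case]
Suppose that $u$ does not scatter. Then $\mathcal Cu$ is an $H^1_m$ solution that blows up at time $0$. Apply \eqref{res} to it and transform back. The scale becomes $\hat\la(t)=t\la(-1/t)$, which obeys one of the two stated laws. In both cases $\hat\la^2/t\to0$, so the factor $e^{ir^2/4t}$ can be removed from the soliton. Finally, $t^{-1}e^{ir^2/4t}z^*(r/t)$ is asymptotic in $L^2$ to a free wave.
\end{proof}

\subsection{Decomposition for arbitrary mass}

\begin{lem}[Decomposition]\label{dec}
Let $u\in H^1_m$ be nonzero with $E[u]\le\ka\int|u|^4$. Then there are unique $\la,\gamma$ such that $u^\flat\in\Sigma$ and $\|u^\flat-Q\|_\HH=o(1)$. We have $\int e(u^\flat)+|u^\flat|^4\lesssim1$. Along a solution, $|\rd_t\la^2|\lesssim1$.
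\end{lem}

\begin{proof}
The hypothesis gives $\|\psi\|^2\le\frac52\ka\int\rho^2$. Consider any sequence with $\|\psi\|^2/\int\rho^2\to0$. By \eqref{sub} and the Gagliardo--Nirenberg inequality, the mass eventually exceeds $\frac12M[Q]$. Rescale so that $a(1)=-1$. The mass in $r\le1$ is then $\frac12M[Q]$.

Apply \eqref{sub} to $\chi_{1/2}u$, and use $\rd_ru=\psi+au/r$ on $[\frac12,1]$. This gives $\|u\|_{H^1(r\le1)}\lesssim1+\|\psi\|$. Hence $\int_{r\le1}\rho^2+\rho(1)^2\lesssim1+\|\psi\|^2$, and \eqref{ext} gives $\int\rho^2\lesssim1+\|\psi\|^2$. It follows that $\int\rho^2+\int e\lesssim1$ and $\psi\to0$.

A subsequence converges weakly in $\HH$ and locally uniformly on $(0,\infty)$. The limit has $\psi=0$, so $ra'=a^2+2a-m(m+2)$ with $a(1)=-1$. It is therefore $Q$, up to a phase. By \eqref{ext} with large $R$, we have $\int\rho^2\to\int Q^4$, and so $\int e\to\int e(Q)$. Hence the convergence is strong in $\HH$.

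The parameters are fixed by the implicit function theorem, as in \cite[Lemma 4.3]{KKO}. Finally, $\rd_t\la^2=-2\beta$. This is bounded because $u^\flat$ is bounded in $H^1_{\rm loc}$, and $A_t[u^\flat]$ is bounded on the supports of the $\ZZ_j$.
\end{proof}

\subsection{Ground state and self-similar profiles}

\begin{prop}[Ground state]\label{gs}
The minimizer in Theorem \ref{main} exists and is unique up to scaling and phase. Normalize it by $Q_g\in\Sigma$, and put $M_g=M[Q_g]$. Then $Q_g$ is near $Q$, $E[Q_g]=0$, and $\nabla E[Q_g]=-\om Q_g$ with $\ka^{3/5}\lesssim\om\lesssim\ka^{1/2}$. Moreover:
\begin{enumerate}
\item $|Q_g|_2\lesssim Qe^{-c\sqrt\om y}$, and $\La Q_g\to\La Q$ in $H^1$ as $\ka\to0$.
\item If $m\ge1$, then $\|\langle y\rangle|Q_g-Q|_2\|=o(1)$. If $m=0$, then $\|\langle y\rangle|(\La+1)Q_g|_1\|\lesssim1$.
\item $\int e^{2h\sqrt\om y}Q_g^2=\infty$ for every $h>1$.
\end{enumerate}
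\end{prop}

\begin{proof}
We have $E[Q]<0$. Normalize a minimizing sequence by Lemma \ref{dec}. It is bounded in $H^1$, compact in $L^4$, and has a nonzero weak limit. This limit is a minimizer, and so is its modulus, which we normalize and call $Q_g$. Since $M_g\le M[Q]$, the function $Q_g$ is near $Q$.

Minimality gives $E[Q_g]=0$ and $\nabla E[Q_g]=-\om Q_g$ with $\om\ge0$. The ODE then gives $Q_g>0$. For $w=Q_g+\eps$ near $Q$, \eqref{convex} becomes
\begin{equation}\label{en}
E[w]+\om(\eps,Q_g)\sim\|\eps\|_\HH^2,\qquad\text{while}\qquad M[w]-M_g=2(\eps,Q_g)+\|\eps\|^2.
\end{equation}
This proves uniqueness. Taking $w=Q$ and using \eqref{Qv} gives $\ka\lesssim\om(Q-Q_g,Q)\lesssim\om\ka^{2/5}$. Also $\om=\eta(Q_g)=O(\sqrt\ka)$.

Let $v=Q_g-Q$. Then $\|v\|^2\le-2(v,Q)\lesssim\ka^{2/5}$. For $y\ge1$ we also have $Q_g^2+|A_t|\lesssim y^{-4}+\ka$. Hence $q=-yQ_g'/Q_g$ solves
\[
yq'=q^2-U,\qquad U=\nu^2+\om y^2+O(\ka^{2/5}+y^{-2}+\ka y^2),\qquad y\ge1.
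\]
Let $y$ exceed a large constant, and put $d=\ka^{2/5}+y^{-2}+\sqrt\om y$. If $q(y)<\inf_{y'\ge y}\sqrt{U(y')}$, then $q$ eventually becomes and stays negative, which contradicts decay. If $q>\nu+Cd$ at some point, with $C$ large, then $q$ blows up at a finite radius. Therefore
\[
q\ge\sqrt{\nu^2+\om y^2/2}-C(\ka^{2/5}+y^{-2}),\qquad|q-\nu|\lesssim d,\qquad|yq'|\lesssim d+d^2.
\]
Since $\ka^{2/5}|\log\om|\lesssim1$, integration gives the bound in (1) for large $y$. On bounded sets, $Q_g\to Q$ smoothly by elliptic regularity. The two convergence statements follow by dominated convergence.

For $m=0$ we have $(\La+1)Q_g=(2-q)Q_g$, and
\[
\int_1^\infty d^2(1+d)^4e^{-c\sqrt\om y}\frac{dy}y\lesssim1+\ka^{4/5}|\log\om|.
\]
This proves (2). For fixed $\ka$, we have $U/y^2\to\om$ and hence $q/y\to\sqrt\om$ as $y\to\infty$. This proves (3).
\end{proof}

The next profiles are modeled on those of \cite{MR1,MR3}. Constants in the lemma may depend on $\ka$ and $\delta$.

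\begin{lem}[Self-similar profiles]\label{prof}
Fix $\ka$ and a small $\delta>0$, and put $\Gamma_b=e^{-(\pi\om-\delta)/|b|}$. For small $|b|$ there is a $C^1$ curve $P_b\in\Sigma$ with $P_0=Q_g$ and
\begin{equation}\label{Pb}
\nabla E[P_b]=ib\La P_b-\om_bP_b+\Psi_b,\qquad\om_b=\om+O(b).
\end{equation}
The functions $|P_b|_2$ and $|\rd_bP_b|_1$ decay exponentially, uniformly in $b$. The error $\Psi_b$ is supported in $y\gtrsim1/|b|$, and
\[
\|\langle y\rangle|\Psi_b|_1\|^2+|(\Psi_b,\La P_b)|\lesssim\Gamma_b.
\]
Finally, as $b\to0$,
\begin{equation}\label{Pb2}
(\rd_bP_b,i\La P_b)\to\tfrac14\|yQ_g\|^2,\qquad b^{-2}(M[P_b]-M_g)\to\tfrac1{4\om}\|yQ_g\|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\delta'\ll\delta$. Choose a smooth even function $\mathcal U$, constant at infinity, with $0\le\mathcal U\le(1-\delta')\om$ and $\mathcal U(x)=x^2/4$ for $x^2/4\le(1-2\delta')\om$. Put $U_b=\mathcal U(by)$.

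Consider $\mathcal L=\nabla^2E[Q_g]+\om$ on real functions. By \eqref{coer}, $\mathcal L-U_b$ is uniformly $H^1$-coercive on the hyperplane $(\cdot,\ZZ_1)=0$. Since $\mathcal L\La Q_g=-2\om Q_g$, it is uniformly negative on $\La Q_g+tQ_g$ for a small fixed $t>0$. By min-max, it is uniformly invertible from $H^1$ to $H^{-1}$. As $\|U_bQ_g\|\lesssim b^2$, the contraction principle gives a real solution of
\[
\nabla E[R_b]+\om R_b=U_bR_b,\qquad\|R_b-Q_g\|_{H^1}\lesssim b^2.
\]

For large $y$ we have $V[R_b]\ge-\delta'\om/4$, uniformly in $b$. The maximum principle gives
\[
|R_b|\lesssim\exp\Big(-\int_0^y\sqrt{(1-\delta'/2)\om-U_b}\,dy'\Big).
\]
The equation gives the same bound for derivatives, up to powers of $y$. Differentiating in $b$ and arguing likewise shows that $\rd_bR_b=O(b)$ in exponentially weighted norms.

The function $P=R_be^{-iby^2/4}$ solves \eqref{Pb} with $\om_b=\om$ and $\Psi=(U_b-b^2y^2/4)P$. The bounds on $\Psi$ follow from
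\[
2\int_0^{2\sqrt\om/|b|}\sqrt{\om-b^2y^2/4}\,dy=\frac{\pi\om}{|b|}.
\]
The first limit in \eqref{Pb2} follows from $(y^2Q_g,\La Q_g)=-\|yQ_g\|^2$. The second follows from
\[
E[R_b]+\tfrac{b^2}8\|yR_b\|^2=E[P]=\tfrac12(\Psi,\La P),\qquad E[R_b]+\tfrac\om2(M[R_b]-M_g)=O(b^4).
\]
Finally, rescale $P$ by $1+O(b)$ and rotate it by $O(b)$ so that it lies in $\Sigma$. Then reparametrize $b$ accordingly.
\end{proof}

\subsection{The local virial estimate}
In this subsection $w$ is near $Q$, and $b$ is a frozen parameter, small depending on $\ka$. The case $b=0$, where $\Gamma_0=0$, is included. We set
\[
P=P_b,\quad\eps=w-P,\quad p_1=(\eps,P),\quad p_2=(\eps,i\La P),\quad\mathfrak m=|\beta-b|+|\eta-\om_b|.
\]
By \eqref{Pb}, we have $\beta(P)=b$, $\eta(P)=\om_b$ and $\VV(P)=-i\Psi_b$. Hence
\begin{equation}\label{mod}
\beta-b=\beta'\eps+o(1)\|\eps\|_\HH,\qquad\eta-\om_b=\eta'\eps+o(1)\|\eps\|_\HH,
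\end{equation}
where $\beta',\eta'\in\HH^*$ are the differentials at $(Q,0)$. A \emph{corrector} is a finite sum $K(\eps)=\sum c_j(\eps,\phi_j)^2$, where the $\phi_j$ are smooth, compactly supported, and independent of $\ka$.

\begin{lem}[Removal of compact terms]\label{rage}
Let $W\ge0$ be weakly sequentially continuous and homogeneous of degree two on $\Sigma_0$. Suppose that $W(\eps)=0$ whenever $L\eps\in\ker H$. For every $\delta_0>0$ there is a corrector $K$ such that, for small $\ka$,
\[
W(\eps)\le\rd_sK(\eps)+\delta_0\|\eps\|_\HH^2.
\]
\end{lem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the complex inner product. Take a dense sequence $f_j$ in $(\ker H)^\perp$ that lies in the domain of $H$. By weak compactness, for some $n$,
\[
W(\eps)\le\tfrac{\delta_0}2\|\eps\|_\HH^2+n\sum_{j\le n}|\langle L\eps,f_j\rangle|^2.
\]
So it suffices to treat $W=|\langle\zeta,f\rangle|^2$, where $\zeta=L\eps$ and $f=f_j$.

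Put $f_t=e^{itH}f$ and
\[
K=-\int_0^{t_0}\Big(1-\frac t{t_0}\Big)|\langle\zeta,f_t\rangle|^2dt.
\]
Along the flow $\zeta_s=-iH\zeta$, the derivative of $K$ is
\[
|\langle\zeta,f\rangle|^2-\frac1{t_0}\int_0^{t_0}|\langle\zeta,f_t\rangle|^2dt.
\]
The last quadratic form has squared Hilbert--Schmidt norm $t_0^{-2}\iint|\langle f_t,f_{t'}\rangle|^2dt\,dt'$. This tends to $0$ as $t_0\to\infty$ by Wiener's theorem, because the spectral measure of $f$ has no atoms.

Fix a large $t_0$. Approximate $t\mapsto f_t$, in the graph norm of $H$, by a step function with values in $C_c^\infty(0,\infty)$. Then $K$ becomes a corrector, with test functions $L^*h$ for $h\in C_c^\infty(0,\infty)$. For such $h$, \eqref{ker} and \eqref{conj} give
\[
\rd_s(\eps,L^*h)=(\VV(w)-\VV(P),L^*h)=(-iH\zeta,h)+o(1)\|\eps\|_\HH.
\]
So the true derivative of $K$ differs from the linear one by $o(1)\|\eps\|_\HH^2$.
\end{proof}

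\begin{prop}[Local virial estimate]\label{lv}
For every $\delta_0>0$ there is a corrector $K$ such that, for small $\ka$,
\begin{equation}\label{law}
\rd_s(p_2+K(\eps))\ge(\om_b+\eta)p_1-(\beta+b)p_2-\delta_0\|\eps\|_\HH^2-C_{\ka,\delta}\Gamma_b.
\end{equation}
If $m=0$, there is also a corrector $K'$ with $\mathfrak m^2\le\rd_sK'+\delta_0\|\eps\|_\HH^2$.
\end{prop}

\begin{proof}
Scaling gives $\nabla^2E[P]\La P=(\La+2)\nabla E[P]$. We compute $\rd_sp_2=(\VV(w),i\La P)$ with this identity and \eqref{Pb}:
\[
\rd_sp_2=(\om_b+\eta)p_1-(\beta+b)p_2-\mathcal W-(\Psi_b,\La P)-(\eps,(\La+2)\Psi_b).
\]
Here
\begin{align*}
\mathcal W&=\mathcal T-(\beta-b)(\eps,i\La(\La+1)P)+(\eta-\om_b)(\eps,(\La+1)P),\\
\mathcal T&=(\nabla E[w]-\nabla E[P]-\nabla^2E[P]\eps,\La P).
\end{align*}
The terms with $\Psi_b$ are acceptable, so it remains to remove $\mathcal W$.

Since $\La P$ is $H^1$-close to $\La Q$ and $L\La Q=0$, we have
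\[
\mathcal T=(L\eps,\mathcal B\eps)+o(1)\|\eps\|_\HH^2.
\]
Here $\mathcal B\eps$ is the second differential of $w\mapsto\DD_ww$ at $Q$, applied to $(\eps,\La Q)$:
\[
\mathcal B\eps=\frac y2Q^2\eps+\frac{\La Q}y\int_0^yQ\Re\eps\,y'dy'+\frac Qy\int_0^y\La Q\Re\eps\,y'dy'.
\]
The operator $\mathcal B:\HH\to L^2$ is compact.

Let $m=0$. Proposition \ref{gs}(2) and \eqref{mod} give
\[
|\mathcal W|\le|(L\eps,\mathcal B\eps)|+C_{\delta_0}(|\beta'\eps|^2+|\eta'\eps|^2)+\tfrac{\delta_0}4\|\eps\|_\HH^2.
\]
Since $\ker H=0$, Lemma \ref{rage} applies and gives both claims.

Let $m\ge1$. Now $\mathcal W=\mathcal W_0+o(1)\|\eps\|_\HH^2$, with the weakly continuous form
\[
\mathcal W_0=(L\eps,\mathcal B\eps)-\beta'\eps\,(\eps,i\La(\La+1)Q)+\eta'\eps\,(\eps,(\La+1)Q).
\]
By Lemma \ref{rage} applied to $|\mathcal W_0|$, it suffices to show that $\mathcal W_0=0$ when $\zeta=L\eps\in\mathbb C\,yQ$.

In that case $iL^*\zeta$ lies in the real span of $\La Q$ and $iQ$, by \eqref{ker}. The definition of $\beta'$ and $\eta'$ then gives
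\[
L^*\zeta=(\beta'\eps)\,i\La Q-(\eta'\eps)\,Q.
\]
Linearizing the scaling identity $L_w\La w=(\La+1)\DD_ww$ gives $\mathcal B=(\La+1)L-L\La$. By density,
\[
(\zeta,\mathcal B\eps)=((1-\La)\zeta,L\eps)+(\La L^*\zeta,\eps)=((\La+1)L^*\zeta,\eps).
\]
Hence $\mathcal W_0=0$.
\end{proof}

\subsection{Asymptotic profile and localization}
For each order $\sigma_0\in\{\frac52,k,k+1\}$, fix a weight $\theta$ that is a multiple of $r^{\sigma_0}$ for $r\le1$ and equals $1$ for large $r$. We require that $0\le\sigma\le\sigma_0$ and $|\sigma_\xi|+|\sigma_{\xi\xi}|\le\delta_1$, where $\delta_1$ is a small constant. Put
\[
\theta_R=\theta(\cdot/R),\quad\Phi_R=\int_r^\infty r'(1-\theta_R)dr',\quad I_R=-\int\Phi_R\rho,\quad\EE_R=\int\theta_R|u|_{-1}^2.
\]
The function $\Phi_R$ is $O(R^2)$ and is supported in $r\lesssim R$. By \eqref{vir}, $I_R''=8E-2\MM_{\theta_R}$.

\begin{lem}[Exterior Morawetz estimate]\label{mor}
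Let $u$ be as in Lemma \ref{dec}. Assume that $\sigma_0=\frac52$, or that $M[u]\le M[Q]+o(1)$. Then for all $R>0$,
\begin{equation}\label{M}
8E-2\MM_{\theta_R}+c\,\EE_R\le8E+CR^{-\sigma_0}\la^{\sigma_0-2}.
\end{equation}
\end{lem}

\begin{proof}
Rescale so that $\la=1$, and let $A$ be a large constant. Since $\theta_R\lesssim(r/R)^{\sigma_0}$, the region $r\le A$ and boundary terms at $A$ contribute $O(R^{-\sigma_0})$. Note also that $\Xi=-\sigma^2+O(\delta_1)$.

Under the mass bound, $|a+\nu|$ is small for $r\ge A$. As $\sigma\le2\nu-1$, the bracket in \eqref{hardy2} is at least $1$ there, and the claim follows.

Now let $\sigma_0=\frac52$, with arbitrary mass. For $r\ge A$ we have $B:=-a-\frac54\ge0.7$. Apply \eqref{cal} with $W=X'$ and $c=(1+\sigma)^{-1/2}$, so that $j=2-\sigma+O(\delta_1)$. Insert the result into \eqref{hardy}. The coefficient of $F^2/r^2$ becomes
\[
\frac{2(a^2-\sigma^2/4-B^2)}{1+\sigma}-O(\delta_1)B\ge\frac{5B}{1+\sigma}-O(\delta_1)B\gtrsim1.
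\]
The coefficient of $\rho F^2$, multiplied by $2(1+\sigma)$, becomes
\[
4\sqrt{1+\sigma}-(2+\sigma)-\frac{(1+\sigma)(2-\sigma)}{2B}-O(\delta_1+\ka)\ge2-\frac{2.25}{1.4}-O(\delta_1+\ka)>\frac13.
\]
Thus $\MM_{\theta_R}\ge c\int\theta_R(\rho/r^2+\rho^2)-CR^{-\sigma_0}$. The definition of $\MM_\theta$ also gives
\[
\MM_{\theta_R}\ge2\int\theta_R|\rd_ru|^2-C\int\theta_R(\rho/r^2+\rho^2).
\]
A convex combination of the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof that negative energy solutions blow up in finite time]
If $E[u]<0$, then Lemma \ref{dec} applies at all times and $\la^2|E|\lesssim1$. By \eqref{M}, $I_R''\le4E$ for a large fixed $R$. Since $I_R$ is bounded, the lifespan is finite.
\end{proof}

From now on $u$ is an $H^1_m$ solution that blows up at $T<\infty$. Lemma \ref{dec} applies near $T$, and $\la\to0$. We write
\[
\tau=T-t,\qquad\bar\la(t)=\sup_{t\le t'<T}\la(t'),\qquad M_R(t)=\int\chi_R\rho(t).
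\]
Thus $\la^2\lesssim\tau$. We call $t$ a \emph{record time} if $\la(t)=\bar\la(t)$. Record times accumulate at $T$.

\begin{prop}[Asymptotic profile and tightness]\label{tight}
There is $z^*\in L^2$ such that $u(t)\to z^*$ in $L^2(r\ge R)$ for every $R>0$. Let $M_*=M[u]-\|z^*\|^2$. For $R$ and $\tau$ small depending on $u$,
\begin{equation}\label{frozen}
\Big|M_R(t)-M_*-\int\chi_R|z^*|^2\Big|\lesssim M_*\frac{\sqrt\tau}R.
\end{equation}
For every $A\ge1$,
\begin{equation}\label{ti}
\liminf_{t\to T}M_{A\bar\la(t)}(t)\ge(1-CA^{-1/9})M_*.
\end{equation}
Consequently $M_*\le M[Q]+o(1)$.
\end{prop}

\begin{proof}
We use the order $\frac52$. Let $I$ be a time interval of length $\ell$ whose double $2I$ lies in the range of the decomposition. Testing \eqref{M} against a bump function gives
\begin{equation}\label{ls}
\int_I\EE_{R'}dt\lesssim\bar M\frac{R'^2}\ell+\ell|E|+\ell R'^{-5/2}\sup_{2I}\la^{1/2}.
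\end{equation}
Here $\bar M\gtrsim1$ is any bound for the mass in the region under consideration. For $R\ge R'$, \eqref{vir} gives
\begin{equation}\label{flux}
|M_R'|\lesssim\min\big\{\EE_{R'},\,R^{-1}(\bar M\EE_{R'})^{1/2}\big\}.
\end{equation}

Take $I=[t,t+\tau/2]$ and $R'=\sqrt\tau$. Then $\int_I\EE_{R'}\lesssim\bar M$. Summing over dyadic intervals gives
\[
\int_t^T\|\rd_ru\|_{L^2(r\ge R)}dt'\lesssim\sqrt{\bar M\tau}\qquad\text{for }R\ge\sqrt\tau.
\]
By the radial Sobolev inequality, $(i\rd_t+\Delta^{(m)})(1-\chi_R)u$ is bounded in $L^2$ by $C_{R,u}(1+\|\rd_ru\|_{L^2(r\ge R)})$. It is therefore integrable up to $T$, and $z^*$ exists. Clearly $M_*\gtrsim1$. For small radii and late times we may now take $\bar M=2M_*$, and \eqref{frozen} follows from \eqref{flux}.

To prove \eqref{ti}, fix a large $A$. Translate and rescale so that the given time is $0$ and $\bar\la(0)=1$. In these units $(T+A)|E|$ tends to zero as the given time approaches the blow-up time. If $T\le4A$, then \eqref{frozen} suffices. Otherwise put $R(t)=\max(A,t^{4/9})$, and follow $M_{R(t)}(t)$ in three stages.
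\begin{itemize}
\item On $[0,A]$, use \eqref{ls} with $R'=\sqrt A$, noting that $\la^2\lesssim A$ on the doubled interval. By \eqref{flux}, $M_A$ changes by $O(M_*A^{-1/2})$.
\item Cover $[A,T-A]$ by dyadic intervals of length $\ell\sim\min(t,T-t)$, and take $R'=\ell^{4/9}\le R(t)$. Since $RR_t\lesssim1$, we have $|\frac d{dt}M_{R(t)}|\lesssim\EE_{R'}$. By \eqref{ls}, each interval contributes $O(M_*\ell^{-1/9}+\ell|E|)$.
\item At $t=T-A$, \eqref{frozen} gives $M_{R(t)}\ge(1-CA^{-1/2})M_*$.
\end{itemize}
Summing proves \eqref{ti}. At record times, $M_{A\bar\la}\le M[Q]+o(1)$ for each fixed $A$, by Lemma \ref{dec}. The constant in \eqref{ti} depends only on $m$, so $M_*\le M[Q]+o(1)$.
\end{proof}

We can now cut away the exterior mass. Let $\vartheta(r)$ increase smoothly from $0$ at $r_0$ to $\pi/2$ at $C_\ka r_0$, with $|r\vartheta'|^2\le\ka$. Put
\[
\tilde u=u\cos\vartheta,\qquad w=\tilde u^\flat.
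\]

\begin{lem}[Localization]\label{loc}
If $r_0$ is small and $t$ is close to $T$, then $w$ is near $Q$ and
\begin{equation}\label{Eloc}
E[w]\le\la^2E[u]+\ka\int_{y\ge r_0/\la}\frac{|w|^2}{y^2}\le C(u,r_0)\la^2.
\end{equation}
Moreover $\beta(w)=-\la_s/\la$, and $w_s-\VV(w)$ is supported in $y\ge r_0/\la$ and bounded in $L^2$. For $R\ll r_0$ and each of the three orders,
\begin{equation}\label{M2}
I_R''+c\,\EE_R[\tilde u]\le8E[\tilde u]+CR^{-\sigma_0}\la^{\sigma_0-2}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{dec}, $w$ is $\HH$-close to $Q$. By Proposition \ref{tight}, $M[w]\le M[Q]+o(1)$, and the mass in the transition region is as small as we like. Hence $w$ is near $Q$.

Let $u_2=u\sin\vartheta$. We have $|a[\tilde u]|\le|a[u]|$ everywhere. On the support of $u_2$, we have $|a[u]|\ge1+\frac12\int_0^r|u_2|^2r'dr'$. So \eqref{negcoer}, applied to $u_2$ with index $-1$, gives
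\[
E[u]\ge E[\tilde u]+c\||u_2|_{-1}\|^2-\frac12\int\vartheta'^2\rho-\frac g2\int|\tilde u|^2|u_2|^2.
\]
The last term is absorbed, since $\|u_2\|_\infty\lesssim\||u_2|_{-1}\|$ and the mass in the transition region is small. Writing $\rho=|\tilde u|^2+|u_2|^2$ in the third term gives \eqref{Eloc}.

For $r\le r_0$, the difference $V[u]-V[\tilde u]$ depends only on $t$. It is absorbed in $\eta$. The remaining error in the equation for $\tilde u$ is supported in the transition region and is $O_{u,r_0}(\la^{-1})$ in $L^2$. Finally,
\[
I_R''=2\MM_{1-\theta_R}[u]=2\MM_{1-\theta_R}[\tilde u]=8E[\tilde u]-2\MM_{\theta_R}[\tilde u],
\]
so \eqref{M2} follows from Lemma \ref{mor}.
\end{proof}

Paired with an exponentially decaying function, $w_s-\VV(w)$ contributes $O(\la^{10})$.

\subsection{Lower bound for the radiation}

\begin{prop}[Radiation estimate]\label{rad}
For every $\delta>0$ there are $h_0>1$ and $c_0,C_0>0$ with the following property. Let $N$ be large, let $t_1$ be close to $T$ with $N(T-t_1)\le c_0r_0^2$, and let $t_1<t_2<T$. Then, with $x=r\sqrt{N/\tau}$,
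\[
\int_{t_1}^{t_2}\Big(\int_{x\le c_0N}e^{2h_0x}\rho-C_0\Big)\frac{dt}\tau\le e^{(2\pi+\delta)N}.
\]
\end{prop}

\begin{proof}
Constants here may depend on $\delta$ but not on $N$, and $\rho,J,a$ refer to $\tilde u$.

\textbf{Step 1.} The weight.

Let $\delta'\ll\delta$. By smoothing the function $((1+\delta')^2-(1-\delta')z^2/16)_+^{1/2}$, we obtain a smooth even $h\ge0$, nonincreasing on $[0,\infty)$ and supported in $|z|<5$, such that
\[
h(0)>1,\qquad|(h^2)'(z)|\le(1-\delta')\frac{|z|}8,\qquad2\int_0^\infty h\le2\pi+\frac\delta2.
\]
Put $\varsigma(x)=1-\frac12(1+x)^{-1/2}$ and $\sigma_1=2xh(x/N)\varsigma(x)$. Let $\sigma=2+\sigma_1$ for $x\le5N$. Beyond $5N$, let $\sigma$ decrease to $0$ by $x=CN$, with $|\sigma_\xi|+|\sigma_{\xi\xi}|\le\delta_1$.

Define $\theta=\theta(x)$ by $x\theta'=\sigma\theta$ and $\theta/x^2\to1$ at $0$. Its final value satisfies $\theta_\infty\lesssim N^2e^{(2\pi+\delta/2)N}$. For suitable $c_0$ and $h_0>1$, we have $\theta/x^2\gtrsim e^{2h_0x}$ on $x\le c_0N$.

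Set $\phi=\frac1{4\tau}\int_0^r r'\sigma\theta\,dr'$. This is a function of $r/\sqrt\tau$, with final value $\phi_\infty\lesssim N\theta_\infty$. Define
\[
\mathcal F=\int r(\theta-\theta_\infty)J+\int(\phi-\phi_\infty)\rho.
\]
Both integrands are supported in $r\le r_0$.

\textbf{Step 2.} Monotonicity.

By \eqref{vir},
\[
\mathcal F'+4\theta_\infty E[\tilde u]=\MM_\theta[\tilde u]+\int\frac{r\sigma\theta}\tau J+\frac{r^2\sigma\theta}{8\tau^2}\rho.
\]
Use \eqref{hardy2} and complete the square in $J$. The right side is then at least
\[
\frac N{2\tau}\int\frac\theta{x^2}\,\mathcal G\rho,\qquad\mathcal G=4a^2+\Xi-9(1+\sigma)(a+\nu)^2+\frac{x^4}{4N^2}\frac\sigma{1+\sigma}.
\]
For $x\ge5N$ we have $r\gg\la$, and $\mathcal G\ge0$ as in Lemma \ref{mor}.

Let $x\le5N$. Then $\sigma+|\sigma_\xi|+|\sigma_{\xi\xi}|\lesssim\langle x\rangle$. Also $\sigma_\xi^2\lesssim x\sigma$, because $h'^2\lesssim h$. Therefore
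\[
\Xi=\tfrac12x^3\rd_x(\sigma_1/x)^2+O(\langle x\rangle)=2x^3h^2(\varsigma^2)'-\mathfrak n+O(\langle x\rangle),
\]
where $\mathfrak n=2x^3\varsigma^2|(h^2)'|/N$ and $h$ is evaluated at $x/N$. We have both $\mathfrak n\le(1-\delta')x^4/4N^2$ and $\mathfrak n\lesssim x\sigma$. Hence
\[
\mathfrak n\le(1-\delta')\frac{x^4}{4N^2}\frac\sigma{1+\sigma}+Cx.
\]
It follows that
\[
\mathcal G\ge cx^3\langle x\rangle^{-3/2}h^2+c\frac{x^4}{N^2}-C\langle x\rangle\ge1-C\mathbf 1_{x\le C}.
\]
In the last step we used the first term for $x\le N$ and the second for $x\ge N$. With \eqref{Eloc}, this gives
\[
\tau\mathcal F'\ge cN\Big(\int_{x\le c_0N}e^{2h_0x}\rho-C_0\Big)-C(u,r_0)\theta_\infty\tau.
\]

\textbf{Step 3.} Boundary terms.

Let $\Phi=\tau^{-1}\int_r^\infty r'(\theta_\infty-\theta)dr'$. Then $|\Phi|+|r\Phi_r|\lesssim N\theta_\infty$, and
\[
\tau\frac d{dt}\int\Phi\rho=2\int r(\theta-\theta_\infty)J+\frac12\int r\Phi_r\rho.
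\]
By the mean value theorem, every interval $[t,t+\tau/2]$ contains a time at which $|\mathcal F|\lesssim N\theta_\infty$. Enlarge $[t_1,t_2]$ to an interval with such endpoints. This costs only $O(1)$, since the integrand is at least $-C_0$. Integrating Step 2 finishes the proof.
\end{proof}

Given times $t_n\to T$, we now use \emph{normalized units}. We translate and rescale so that $t_n=0$ and $\bar\la(0)=1$, and we call the blow-up time $T_n$. We let $r_0$, in the original units, tend to zero sufficiently slowly with $n$. Write $o_n(1)$ for errors that vanish as $n\to\infty$ with all other parameters fixed. By Proposition \ref{tight} and Lemma \ref{loc}, uniformly on $[0,T_n)$,
\begin{equation}\label{norm}
\la\le1,\quad M[\tilde u]=M_*+o_n(1),\quad E[\tilde u]\le\frac{o_n(1)}{1+T_n},\quad\int_{r\ge A}|\tilde u|^2\lesssim A^{-1/9}+o_n(1).
\end{equation}
The cutoff radius tends to infinity in these units.

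\begin{cor}[Long intervals]\label{long}
We have $\displaystyle\limsup_{t\to T}\bar\la(t)^{-k}\int_t^T\la^{k-2}dt'=\infty$.
\end{cor}

\begin{proof}
We first show that $\tau/\bar\la^2$ is unbounded, which is the claim for $m=0$. Suppose not. Since $\la^2\lesssim\tau$ and $\la^2$ is Lipschitz, we have $\la^2\sim\tau$ on a set of positive lower density for the measure $dt/\tau$. At such times a fixed amount of mass lies at $x\sim\sqrt N$. The inner integral in Proposition \ref{rad} is then at least $ce^{c\sqrt N}$. For large $N$, letting $t_2\to T$ gives a contradiction.

Now let $m\ge1$, and suppose that the claim fails. Choose $t_n$ with $T_n\to\infty$. Replacing $t_n$ by the last record time not exceeding it, we may assume that $\la(0)=1$. By assumption $\int_0^{T_n}\la^{k-2}dt\le C$, where constants may now depend on $u$.

Use the order $k+1\ge5$, and let $R\ge1$. The function $f_R=I_R+\Phi_R(0)M_*$ satisfies
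\[
f_R=\int(\Phi_R(0)-\Phi_R)|\tilde u|^2+o_n(1),\qquad\Phi_R(0)-\Phi_R\sim\min(r,R)^2.
\]
In particular $|f_R|\lesssim R^2$ and $f_R(0)\gtrsim1$. By \eqref{M2}, for $0\le t\le t'<T_n$,
\[
f_R'(t')+c\int_t^{t'}\EE_R\le f_R'(t)+CR^{-5}+o_n(1).
\]
Since $f_R$ is bounded, this forces $f_R'\ge-CR^{-5}-o_n(1)$ on $[0,T_n/2]$. It also forces $f_R'(\ell)\lesssim R^2/\ell+R^{-5}+o_n(1)$ for each $\ell\ge1$. Consequently, for large $R$ and $n$,
\begin{equation}\label{low}
f_R\gtrsim1\quad\text{on }[0,2R^{9/2}],
\end{equation}
and for all $R\ge1$,
\[
\int_\ell^{T_n/2}\EE_R\,dt\lesssim\frac{R^2}\ell+R^{-5}+o_n(1).
\]

In particular $\EE_1=o_n(1)$ at some time in $[\ell,T_n/2]$. By \eqref{norm}, the mass of $\tilde u$ in $r\ge1$ is $o_n(1)$ at that time. So \eqref{flux} gives, for all $t\in[\ell,2\ell]$ and $R'\ge1$,
\[
\int_{r\ge2R'}|\tilde u|^2\lesssim\frac{R'^2}\ell+R'^{-5}+o_n(1).
\]
Choose $t\in[\ell,2\ell]$ with $\EE_1\lesssim1/\ell$, and sum over dyadic $R'\in[A,R]$:
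\[
f_R(t)\lesssim\int_{r\le2A}r^2\rho+\frac{R^4}\ell+A^{-3}+o_n(1).
\]
For fixed $A$, the first term tends to zero as $\ell\to\infty$. Take $\ell=R^{9/2}$, with $A$ large, then $R$ large, then $n$ large. This contradicts \eqref{low}.
\end{proof}

\subsection{Quantization of the concentrated mass}

\begin{prop}[Quantization]\label{quant}
We have $M_*=M_g$.
\end{prop}

\begin{proof}
We take $b=0$, so that $P=Q_g$ and $\eps=w-Q_g$. Put $2\mu=M_*-M_g$. By Corollary \ref{long}, we can choose normalized units with
\[
Z_n=\int_0^{T_n}\la^{k-2}dt\to\infty.
\]
By \eqref{en} and \eqref{norm}, we have $p_1\ge-o_n(1)$ and
\begin{equation}\label{p1}
p_1=\mu-\tfrac12\|\eps\|^2+o_n(1).
\end{equation}
Hence $\mu\ge0$. Also $\mu=o(1)$, by Proposition \ref{tight}. Suppose that $\mu>0$. For large $n$, we then have
\begin{equation}\label{apr}
\|\eps\|^2\lesssim\mu,\qquad\mathfrak m^2\lesssim\|\eps\|_\HH^2\lesssim\om\mu.
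\end{equation}

\textbf{Step 1.} Time averages.

Let $0\le\varphi_n\le1$ be supported in $(0,T_n)$ and equal to $1$ on $[1,T_n-1]$, with two bounded derivatives. Along a fixed free ultrafilter, set
\[
\av{G}=\lim_n\frac1{Z_n}\int\varphi_nG\,\la^{k-2}dt,\qquad\bar\eta=\av\eta.
\]
If $\la^{k-2}G$ is the first or second time derivative of a function bounded uniformly in $n$, then $\av G=0$. In particular, let $G(w)$ be a polynomial in pairings of $w$ with fixed, exponentially decaying functions. Differentiating $\la^kG$ gives
\begin{equation}\label{rule}
\av{\rd_sG}=k\av{\beta G}.
\end{equation}

Let $\|\cdot\|_R$ be the $L^2$ norm over $y\le R/\la$. Averaging \eqref{M2} with the order $k$ gives
\[
\av{\|y^{k/2}|w|_{-1}\|_R^2}\lesssim1\qquad\text{uniformly in }R.
\]
Thus the contribution of the shell $R\le r\le2R$ tends to zero as $R\to\infty$. We write $o_R(1)$ for errors whose average has this property, for fixed $\ka$.

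Below we use the weight $\theta=y^k\chi_{R/\la}$, which corresponds to $r^k\chi_R$. All terms supported in the shell are $o_R(1)$. For the quartic terms this follows from the one-dimensional Sobolev inequality. Since $\int r^{k+1}\chi_RJ$ is the derivative of a bounded function, $\av{\MM_\theta[w]}=0$.

\textbf{Step 2.} The mean frequency is almost nonnegative.

Let $v=w-Q$ and $\psi=\DD_ww$, and put
\[
S_0=\|y^{k/2}|v|_{-1}\|_R,\qquad S_1=\|y^{k/2}\psi\|_R.
\]
Recall that $\|v\|_\HH+\|\psi\|\lesssim\sqrt\ka$ and $\|v\|=o(1)$. By \eqref{Qv}, for $y\le R/\la$,
\[
|a-a[Q]|\lesssim\ka^{2/5}+\|v\|_R^2\lesssim\ka^{2/5}+o(1)\min(1,S_0).
\]
We have $\DD_wv=\psi+(a-a[Q])Q/y$, and an integration by parts gives
\[
\int_{y\le R/\la}y^{k-1}\Re(\bar v\,\DD_wv)\ge\int_{y\le R/\la}\Big(-a-\frac k2\Big)y^{k-2}|v|^2.
\]
For large $y$ we have $-a-\frac k2\ge\frac12$. Since $y^{k/2-1}Q\in L^2$, we conclude that $S_0\lesssim S_1+\ka^{2/5}$.

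For the weight $y^k$, the bracket in \eqref{sd} equals $2k(a+\nu)y^{k-1}$. Therefore
\[
\av{2(k+1)S_1^2+2k\textstyle\int_{y\le R/\la}(a+\nu)y^{k-1}\Re(\bar w\psi)}=O(\ka)+o_R(1).
\]
Replacing $a$ and $w$ in the integral by $a[Q]$ and $Q$ costs $O((\ka^{2/5}+o(1)S_0)S_1+\ka)$. Moreover,
\[
2k(a[Q]+\nu)y^{k-1}Q=\frac{2k^2y^{k-1}}{1+y^k}Q=kLQ.
\]
Hence
\[
c\av{S_0^2}+k\av{(\psi,LQ)}\le C\ka^{4/5}+o_R(1).
\]

To identify the linear term, let $\phi=\chi_{1/\ka}Q$ and $G=(v,i\phi)$. Then
\[
\rd_sG=\beta(v,i\La\phi)-\eta(w,\phi)-(\psi,L_w\phi)+\ka(|w|^2w,\phi).
\]
We have $|\beta|+|\eta|\lesssim\sqrt\ka$. We also have $\|L_w\phi-LQ\|\lesssim\sqrt\ka$, by the formula for $L_w$ and the bound $\|v\|_{L^4}^2\lesssim\sqrt\ka$. So \eqref{Qv} and \eqref{rule} give
\[
\av{(\psi,LQ)}=-M[Q]\bar\eta+O(\ka^{9/10}).
\]
Altogether,
\[
c\av{S_0^2}\le kM[Q]\bar\eta+C\ka^{4/5}+o_R(1).
\]

The same computation applies to the standing wave itself, for which $\eta=\om$. Since $\ka^{4/5}=o(\om)$, it gives $\|y^{k/2}|Q_g-Q|_{-1}\|^2\lesssim\om$. With $S=\|y^{k/2}|\eps|_{-1}\|_R$, we have proved
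\begin{equation}\label{one}
\bar\eta\ge-o(\om),\qquad\av{S^2}\lesssim\om+|\bar\eta|+o_R(1).
\end{equation}

\textbf{Step 3.} The remainder carries little mass.

Up to a time-dependent phase, on $r\le r_0$ we have
\[
(i\rd_t+\Delta-V[\tilde u])\eps^\sharp=\la^{-2}\mathcal S^\sharp,\qquad\mathcal S=-i\beta\La P+(\eta-\om)P+(V[w]-V[P])P.
\]
By Proposition \ref{gs}(1), $\|y^\nu|P|_1\|\lesssim\om^{-1/2}$ and $y^\nu P\lesssim\min(1,y^2)$. Also
\[
|a[w]-a[P]|\lesssim\langle y\rangle^{1/2}\|\eps\|_\HH+\|\eps\|^2,\qquad\||w|^2-P^2\|\lesssim\|\eps\|_\HH.
\]
The operator $f\mapsto\int_y^\infty f\,dy'/y'$ is bounded on $L^2$, which handles $A_t$. Hence
\[
\|y^\nu\mathcal S\|\lesssim\om^{-1/2}\mathfrak m+\|\eps\|_\HH+\|\eps\|^2.
\]

The quantity $\int r^{k+1}\chi_RJ[\eps^\sharp]$ differs from $\int r^{k+1}\chi_RJ[u]$ by a bounded function. So its derivative has average zero. That derivative is $\la^{k-2}$ times
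\[
\int2X'|\rd_y\eps|^2+\Big(2\theta\frac{a^2}{y^2}-\frac12\Delta D+gX\rd_y|w|^2\Big)|\eps|^2+O\big(\|y^\nu\mathcal S\|S\big)+o_R(1).
\]
Hardy's inequality gives
\[
\int\theta|\rd_y\eps|^2\ge\frac{k^2}4\int\theta\frac{|\eps|^2}{y^2}-o_R(1).
\]
For large $y$ we have $2a^2-k^2/2\ge1$. So the terms without $g$ are at least $cS^2-C\|\eps\|_\HH^2-o_R(1)$.

In the term with $g$, expand $|w|^2=P^2+2P\Re\eps+|\eps|^2$, and integrate the last part by parts. Use the bounds $y^k|P|_1^2\lesssim\langle y\rangle^{-2}$, $y|P|_1\lesssim1$, and $y^{k/2}|\eps|\lesssim S$ for $y\le R/\la$. The term is then $O(\|\eps\|_\HH^2+\|\eps\|S^2)+o_R(1)$. With \eqref{apr}, we obtain
\begin{equation}\label{two}
\av{S^2}\lesssim\om^{-1}\av{\mathfrak m^2}+\om\mu+\mu^2+o_R(1).
\end{equation}

Let $Y=\|y|\eps|_{-1}\|_R^2$. We claim that, up to $o_R(1)$,
\begin{equation}\label{Y}
\av Y=o(\mu),\qquad\av{\mathfrak m^2}\av Y=o(1)\,\om\mu(\om+|\bar\eta|).
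\end{equation}
If $m\ge1$, then $k\ge4$, and $Y\lesssim A^2\om\mu+A^{-2}S^2$ for every $A\ge1$. Let $A\to\infty$ slowly as $\ka\to0$. Then \eqref{Y} follows from \eqref{apr}, \eqref{one} and \eqref{two}. If $m=0$, then $Y=S^2$. The last part of Proposition \ref{lv} and \eqref{rule} give $\av{\mathfrak m^2}=o(\om\mu)$, and \eqref{Y} follows again.

\textbf{Step 4.} Conclusion.

By the last bound in \eqref{norm},
\[
\|\eps\|^2\lesssim\min(\mu,Y)+o_R(1).
\]
To bound $p_2$, use the order $k+1\ge3$. By \eqref{M2} and \eqref{norm}, $I_R''\le CR^{-3}$ for large $n$. Also $|I_R|\lesssim R^2$. Hence $|I_R'|\lesssim R^{-1/2}$ on $[R^{5/2},T_n-R^{5/2}]$. The remaining times have zero average weight, and $p_2$ is bounded. On the other hand,
\[
\tfrac12I_R'=\int y(1-\theta_{R/\la})J[w]=-2p_2+\int y(1-\theta_{R/\la})J[\eps]+o_R(1).
\]
Applying this with a small multiple of $R$ gives $|p_2|\lesssim\sqrt{\mu Y}+o_R(1)$.

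Now average \eqref{law}. By \eqref{rule} and \eqref{apr},
\[
\av{(\om+\eta)p_1}\le(k+1)\av{\beta p_2}+(C\delta_0+o(1))\om\mu.
\]
Insert \eqref{p1} and the last two bounds:
\[
(\om+\bar\eta)\mu\lesssim(\delta_0+o(1))\om\mu+\om\av Y+\big(\mu\av{\mathfrak m^2}\av Y\big)^{1/2}+o_R(1).
\]
Use \eqref{Y} and let $R\to\infty$. This gives
\[
(\om+\bar\eta)\mu\lesssim(\delta_0+o(1))(\om+|\bar\eta|)\mu.
\]
By \eqref{one}, $\om+\bar\eta\ge\frac12(\om+|\bar\eta|)$. Choosing $\delta_0$ small and then $\ka$ small gives a contradiction. Both choices depend only on $m$.
\end{proof}

\begin{proof}[Proof of \eqref{res}]
Return to the original units, with $r_0$ fixed. By \eqref{en}, \eqref{Eloc} and Proposition \ref{quant},
\[
\limsup_{t\to T}\|w-Q_g\|^2\le\limsup_{t\to T}(M[w]-M_g)\le\int_{r\le C_\ka r_0}|z^*|^2.
\]
Since $r_0$ is arbitrary and $u(t)\to z^*$ in $L^2(r\ge r_0)$, we obtain \eqref{res}. In particular $w\rightharpoonup Q_g$ for fixed $r_0$. So \eqref{en} and \eqref{Eloc} also give $\|w-Q_g\|_\HH\to0$.
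\end{proof}

\subsection{Laws for $\la(t)$}
Fix $\ka$, $r_0$, and a small $\delta>0$ in Lemma \ref{prof}. Constants may now depend on these and on $u$, and $o(1)$ refers to the limit $t\to T$. Note that $s\to\infty$, because $\la\to0$ and $\beta$ is bounded.

We use the corrector of Proposition \ref{lv}, with $\delta_0$ small compared with the constant in \eqref{convex}. By \eqref{Pb2} and the implicit function theorem, there is a $C^1$ function $b(s)\to0$ such that
\[
p_2+K(\eps)=0,\qquad\eps=w-P_b.
\]
In particular $|p_2|\lesssim\|\eps\|_\HH^2$.

\begin{lem}[Modulation inequalities]\label{ode}
There are $C_1\ge0$, with $C_1=0$ if $E[u]<0$, and functions $\la_\pm=(1+o(1))\la$, such that
\begin{gather}
b_s\ge c(\|\eps\|_\HH^2+\la^2)-C_1\la^2-C\Gamma_b,\label{bs}\\
-(\log\la_-)_s\ge(1+o(1))b-CC_1\la^2,\qquad-(\log\la_+)_s\le(1+o(1))b+CC_1\la^2.\label{ls2}
\end{gather}
Moreover $p_1\ge-C(\la^2+\Gamma_b)$.
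\end{lem}

\begin{proof}
We have $E[P_b]=\frac12(\Psi_b,\La P_b)$ and $(\nabla E[P_b],\eps)=bp_2-\om_bp_1+(\Psi_b,\eps)$. So \eqref{convex} and \eqref{Eloc} give
\[
\om_bp_1\ge c\|\eps\|_\HH^2-\la^2E[u]-C\Gamma_b-C\la^{10},
\]
where $c$ depends only on $m$. Differentiating the relation that defines $b$ gives
\[
\big(\tfrac14\|yQ_g\|^2+o(1)\big)b_s=\rd_s(p_2+K)+O(\la^{10}),
\]
where $b$ is frozen on the right. Since $\om_b+\eta\to2\om$ and $\beta+b\to0$, \eqref{law} gives \eqref{bs}.

Let $G=(w-Q_g,y^2Q_g)$, which tends to zero. Since $(\nabla^2E[Q_g]+\om)(iy^2Q_g)=-4i\La Q_g$,
\[
\rd_sG=\beta\|yQ_g\|^2-4(w-Q_g,i\La Q_g)+O(\|w-Q_g\|_\HH^2).
\]
By \eqref{Pb2}, this equals $(\beta-(1+o(1))b)\|yQ_g\|^2+O(\|\eps\|_\HH^2)$. Hence $\tilde\la=\la\exp(G/\|yQ_g\|^2)$ satisfies
\[
-(\log\tilde\la)_s=(1+o(1))b+O(\|\eps\|_\HH^2+\la^2).
\]
Take $\la_\pm=\tilde\la e^{\pm Cb}$ with $C$ large, and use \eqref{bs}.
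\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]\

\textbf{Step 1.} The dichotomy.

Let $C_2$ be a large multiple of $\sqrt{C_1}$. Suppose first that $b\le C_2\la$ at all late times. Then \eqref{ls2} gives $-(\la_+)_t\lesssim C_2+C_1\la$, and so $\la\lesssim\tau$. This case cannot occur if $E[u]<0$, because $\la_+$ would then be nondecreasing.

Otherwise $b>C_2\la$ at some arbitrarily late time. As long as $b>C_2\la_-/2$, we have
\[
-(\log\la_-)_s\ge0.9\,b,\qquad b_s\ge-0.1\,b^2.
\]
Thus $b/\la_-^{1/2}$ increases and $\la_-$ decreases. The condition therefore persists. For all later times we have $b>0$ and $\la\lesssim b^2$. It remains to prove \eqref{loglog} in this case.

\textbf{Step 2.} Lower bound for $\la$.

By \eqref{bs}, $b_s\ge-Cb^4$. Hence $b\gtrsim s^{-1/3}$ and $\la\le e^{-cs^{2/3}}$. This improves \eqref{bs} to
\begin{equation}\label{bs2}
b_s\ge c\|\eps\|_\HH^2-C\Gamma_b-s^{-10}.
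\end{equation}
Let $\pi_-=\pi\om-2\delta$. Then $(e^{\pi_-/b})_s\le1+s^{-9}e^{\pi_-/b}$, and so
\[
b\ge\frac{\pi_--o(1)}{\log s}.
\]
By \eqref{ls2}, it follows that $s/\log s\lesssim|\log\la|\lesssim s$.

Next, $(\la_-^2/b)_s\le-(2-o(1))\la^2$, and $\la_-^2/b\to0$. Integrating gives
\begin{equation}\label{taub}
\tau\le(1+o(1))\frac{\la^2}{2b}.
\end{equation}
Since also $\la^2\lesssim\tau$, we have $|\log\tau|\sim|\log\la|$. Thus $\log|\log\tau|=(1+o(1))\log s$, and
\[
\liminf_{t\to T}\frac{\la^2\log|\log\tau|}\tau\ge2\pi_-.
\]

\textbf{Step 3.} A time at which $b$ is small.

Let $\pi_+=\pi\om+\delta$, let $\ell$ be large, and put $N=\om\log\ell/(2\pi_+)$. Suppose that $\la^2/2\tau\ge\pi_+/\log\ell$ throughout the range $\ell/2\le|\log\tau|\le\ell$. Then $x\ge\sqrt\om y$ in Proposition \ref{rad}.

Since $w\to Q_g$ locally, Proposition \ref{gs}(3) shows that the inner integral there exceeds $C_0+1$ for large $\ell$. Hence $\ell/2\le e^{(2\pi+\delta')N}$ for any fixed $\delta'>0$ and all large $\ell$. This is false when $\delta'$ is small. By \eqref{taub}, there is therefore a time $s_2$ in this range with
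\[
b(s_2)\le\frac{\pi_++o(1)}{\log\ell}.
\]

In this range $s\gtrsim\ell$. As long as $b\le1.05\,\pi_+/\log\ell$, \eqref{bs2} gives $b_s\ge c\|\eps\|_\HH^2-\ell^{-0.9}$. Integrating backward, we find that $b\le b(s_2)+\ell^{-0.4}$ on $[s_2-\sqrt\ell,s_2]$. We also find a time $s_1$ in this interval with $\|\eps(s_1)\|_\HH^2\lesssim\ell^{-1/2}$.

\textbf{Step 4.} Upper bound for $\la$.

Put $R=\ell^{1/10}\sqrt{\tau(s_1)}$. By Step 2,
\[
\ell^{1/10}\lesssim R/\la(s_1)\lesssim\ell^{1/10}\sqrt{\log\ell}.
\]
By the choice of $s_1$ and \eqref{frozen}, for all $s\ge s_1$,
\[
M_R(s)\le M_R(s_1)+C\ell^{-1/10}\le M[P_{b(s_1)}]+C\ell^{-1/10}.
\]
On the other hand, $R/\la(s)\gtrsim\ell^{1/10}$ and $p_1\ge-o(b^2)$. Hence
\[
M_R(s)\ge M[P_{b(s)}]-o(b(s)^2)-\ell^{-1}.
\]
By \eqref{Pb2}, we conclude that
\[
b(s)^2\le(1+o(1))b(s_1)^2+C\ell^{-1/10}.
\]

Apply this at the time when $|\log\tau|=\ell$. Since $\ell$ is arbitrary, we obtain $b\le(\pi_++o(1))/\log s$ for all large $s$. The inequality for $\la_+$ in \eqref{ls2} now gives
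\[
\tau=\int_s^\infty\la^2ds'\ge(1-o(1))\frac{\la^2\log s}{2\pi_+}.
\]
Therefore
\[
\limsup_{t\to T}\frac{\la^2\log|\log\tau|}\tau\le2\pi_+.
\]

The conclusions of the two cases in Step 1 exclude each other, so the case that occurs does not depend on $\delta$. Letting $\delta\to0$ proves \eqref{loglog}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBS1} L. Berg\'e, A. de Bouard, J.-C. Saut, \emph{Blowing up time-dependent solutions of the planar, Chern--Simons gauged nonlinear Schr\"odinger equation}, Nonlinearity 8 (1995), 235--253.
\bibitem{BBS2} L. Berg\'e, A. de Bouard, J.-C. Saut, \emph{Collapse of Chern--Simons-gauged matter fields}, Phys. Rev. Lett. 74 (1995), 3907--3911.
\bibitem{BHS} J. Byeon, H. Huh, J. Seok, \emph{Standing waves of nonlinear Schr\"odinger equations with the gauge field}, J. Funct. Anal. 263 (2012).
\bibitem{Dod} B. Dodson, \emph{Rigidity for the non self-dual Chern--Simons--Schr\"odinger equation at the level of the soliton}, arXiv:2408.00128.
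\bibitem{EKPV} L. Escauriaza, C. Kenig, G. Ponce, L. Vega, \emph{Hardy's uncertainty principle, convexity and Schr\"odinger evolutions}, J. Eur. Math. Soc. 10 (2008).
\bibitem{FMR} G. Fibich, F. Merle, P. Rapha\"el, \emph{Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation}, Phys. D 220 (2006).
\bibitem{FH} R. Froese, I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).
\bibitem{JP} R. Jackiw, S.-Y. Pi, \emph{Soliton solutions to the gauged nonlinear Schr\"odinger equation on the plane}, Phys. Rev. Lett. 64 (1990).
\bibitem{Kim} K. Kim, \emph{Rigidity of smooth finite-time blow-up for equivariant self-dual Chern--Simons--Schr\"odinger equation}, arXiv:2210.05412.
\bibitem{KK1} K. Kim, S. Kwon, \emph{On pseudoconformal blow-up solutions to the self-dual Chern--Simons--Schr\"odinger equation: existence, uniqueness, and instability}, Mem. Amer. Math. Soc. (2023), arXiv:1909.01055.
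\bibitem{KK2} K. Kim, S. Kwon, \emph{Construction of blow-up manifolds to the equivariant self-dual Chern--Simons--Schr\"odinger equation}, Ann. PDE 9 (2023).
\bibitem{KKO} K. Kim, S. Kwon, S.-J. Oh, \emph{Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class}, Amer. J. Math. 147 (2025), 1475--1508. Numbering as in arXiv:2202.07314.
\bibitem{KKO2} K. Kim, S. Kwon, S.-J. Oh, \emph{Blow-up dynamics for smooth finite energy radial data solutions to the self-dual Chern--Simons--Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem{TKK} T. Kim, S. Kwon, \emph{Soliton resolution for Calogero--Moser derivative nonlinear Schr\"odinger equation}, arXiv:2408.12843.
\bibitem{KwK} B. Kwak, S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.
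\bibitem{LL} Z. Li, B. Liu, \emph{On threshold solutions of the equivariant Chern--Simons--Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 39 (2022), 371--417.
\bibitem{LS} B. Liu, P. Smith, \emph{Global wellposedness of the equivariant Chern--Simons--Schr\"odinger equation}, Rev. Mat. Iberoam. 32 (2016), 751--794.
\bibitem{MM} Y. Martel, F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. 79 (2000).
\bibitem{MR1} F. Merle, P. Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. 161 (2005), 157--222; \emph{Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation}, Geom. Funct. Anal. 13 (2003).
\bibitem{MR2} F. Merle, P. Rapha\"el, \emph{On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation}, Invent. Math. 156 (2004), 565--672.
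\bibitem{MR3} F. Merle, P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006), 37--90.
\bibitem{MR4} F. Merle, P. Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. 253 (2005).
\bibitem{OT} T. Ogawa, Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991).
\bibitem{Per} G. Perelman, \emph{On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e 2 (2001).
\bibitem{R} P. Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. 331 (2005).
\bibitem{Zh} L. Zhang, \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2612.14629.
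\end{thebibliography}
\end{document}
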